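\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\PT}{\mathbf{P}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\coNP}{\mathbf{co\textrm{-}NP}}
\newcommand{\Cert}{\mathrm{CERT}}
\newcommand{\SAT}{\mathrm{SAT}}
\newcommand{\dep}[1]{\mathrm{dep}(#1)}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\ptr}[1]{\mathsf{#1}}
\newcommand{\word}{\mathrm{word}}
\newcommand{\conf}{\mathrm{conf}}

\begin{document}

\title[Entailment from a Dependence Atom Admits No Dichotomy]{Entailment from a Dependence Atom Admits No Dichotomy: Intermediate and Undecidable Cases of Consistent Query Answering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Entailment from dependence atoms amounts to quantification over the maximal subteams that satisfy them. When the formulae are the input, its complexity in propositional and modal dependence logic is known exactly. When the formulae are fixed and the team is the input, one obtains consistent query answering under primary keys. A long-standing conjecture states that for every Boolean conjunctive query this problem is either in $\PT$ or $\coNP$-complete. We show that the conjecture is false unless $\PT=\NP$. It fails already for constant-free queries over a single team with a single dependence atom, and these queries realize infinitely many polynomial-time degrees. We also prove, with no complexity-theoretic assumption, that it is undecidable whether a conjunctive query has a consistent first-order rewriting.
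\end{abstract}

\maketitle

\section{Introduction}

A dependence between attributes is a property of a whole table and cannot be seen in any one row. Dependence logic \cite{V07} is built on this observation. Its formulae are evaluated over \emph{teams}, that is, sets of assignments, and its atom
\begin{equation}\label{eq:dep}
\dep{x_1,\ldots,x_k}
\end{equation}
states that within the team $x_k$ is a function of $x_1,\ldots,x_{k-1}$. In database terms a team is a relation and \eqref{eq:dep} is a functional dependency. This article concerns the complexity of deciding what follows from such atoms. The question has two natural versions.

In the first version the formulae are the input. Hannula \cite{H19} proved that entailment in propositional and modal dependence logic is $\mathbf{co\textrm{-}NEXPTIME}^{\NP}$-complete, and his lower bound uses only dependence atoms as premises. By downward closure, a set $\Sigma$ of atoms entails a formula $\phi$ of propositional dependence logic exactly when $\phi$ holds in all maximal subteams of the complete Boolean team that satisfy $\Sigma$. For a single atom these subteams are the graphs of the witnessing Boolean functions on which the proofs of \cite{H19} are based.

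In the second version, which is our subject, the atoms and the conclusion are fixed and the ambient team is the input. The maximal subteams are then called \emph{repairs}, and the problem is known as \emph{consistent query answering} \cite{ABC99}. In its basic case each relation carries one primary key, and the conclusion is a Boolean conjunctive query $q$. The problem $\Cert(q)$ asks whether $q$ holds in every repair of a given database. It always belongs to $\coNP$.

The classification of these problems was begun by Fuxman and Miller \cite{FM07}. It has been guided by the \emph{dichotomy conjecture}, according to which every $\Cert(q)$ is in $\PT$ or $\coNP$-complete (see \cite{AK09,F15,FPSS23,PSS24}). Koutris and Wijsen confirmed the conjecture for queries in which no relation symbol is repeated, and showed that for these one can decide whether $\Cert(q)$ is first-order definable \cite{KW17,KW21}. Hannula and Wijsen extended the latter result to unary foreign keys \cite{HW22}. With repeated symbols, the conjecture has been proved for path queries \cite{KOW21} and for queries with two atoms \cite{PSS24}. Fontaine \cite{F15} showed that a dichotomy for unions of conjunctive queries would imply the dichotomy for conservative constraint satisfaction. To our knowledge both the conjecture and the decidability of first-order rewritability have remained open for general conjunctive queries.

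We answer both questions in the negative. Our main result (Theorem~\ref{thm:main}) is that conjunctive queries can express satisfiability with any prescribed amount of nondeterminism. For every polynomial-time computable bound $m$, some $\Cert(q)$ is polynomial-time equivalent to the unsatisfiability problem for circuits with $m(n)$ inputs. It follows that the dichotomy conjecture holds if and only if $\PT=\NP$. If $\PT\neq\NP$, then the problems $\Cert(q)$ fall into infinitely many polynomial-time degrees, and it is undecidable which of them are tractable. The bound $m(n)\approx\log^2 n$ gives a concrete query that is solvable in quasi-polynomial time, but not in polynomial time under the exponential time hypothesis. A variant of the construction shows unconditionally that first-order rewritability is undecidable (Theorem~\ref{thm:fo}). All of this holds for constant-free queries over one relation with one atom \eqref{eq:dep}. Table~\ref{tab} compares the results with earlier ones.

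The idea of defeating a dichotomy by letting the input carry a computation goes back to Feder and Vardi \cite{FV98}. Lutz and Wolter \cite{LW17} applied it to ontologies with functional roles, and Hernich et al.\ \cite{HLPW17} adapted it to inputs that may prescribe part of a run. One would like to compute a flag that records that the input is well formed, and let this flag switch on the hard constraints. This fails for repairs, because a database can force any flag by offering no alternative to it. Moreover, a conjunctive query has neither inequality nor disjunction. We use three devices to overcome these obstacles. First, two copies of a keyed relation together behave as a partial function. Second, a selector that is fixed by the \emph{opposite} choice in a block lets one conjunctive query act as a union. Third, each nondeterministic choice is wired in series with its own verification of the computation, so that tampering with the verification destroys the choice.

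\medskip\noindent
\textbf{Organization.} Section~\ref{sect:prelim} defines the problems. Section~\ref{sect:schemes} introduces clause schemes and translates them into conjunctive queries, and Section~\ref{sect:tm} gives schemes for Turing machines. Sections~\ref{sect:upper} and~\ref{sect:lower} prove matching upper and lower bounds, which are combined in Section~\ref{sect:main}. Section~\ref{sect:fo} treats first-order rewritability, and Section~\ref{sect:conclusion} concludes. We write $\leq_m$ and $\leq_T$ for polynomial-time many-one and Turing reducibility. The query is always fixed when running times are measured.

\section{Teams, Repairs and Queries}\label{sect:prelim}

Fix a countably infinite set of \emph{values} that contains $0$ and $1$. A \emph{fact} is an expression $R(a_1,\ldots,a_k)$, where $R$ is a relation symbol of arity $k\geq 2$ and the $a_i$ are values. A \emph{database} is a finite set of facts. Its $R$-facts form a team over $x_1,\ldots,x_k$, on which we impose the atom \eqref{eq:dep}. Thus the first $k-1$ entries of a fact are its \emph{key}. This is a special case of a primary key, so our negative results apply to the general case as well.

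A \emph{block} of a database $D$ is a maximal nonempty set of its facts with the same symbol and key. A \emph{repair} of $D$ is a maximal subset that satisfies the dependence atoms. Equivalently, it contains exactly one fact of each block.

A \emph{(Boolean conjunctive) query} $q$ is a finite set of atoms $R(t_1,\ldots,t_k)$ whose entries are variables or values. Values that occur in $q$ are called \emph{constants}. A \emph{match} of $q$ in $D$ is a map from variables to values that sends every atom of $q$ to a fact of $D$. We say that the match \emph{uses} these facts and that $q$ \emph{holds} in $D$.

\begin{defi}
$\Cert(q)$ is the set of databases $D$ such that $q$ holds in every repair of $D$. The query $q$ is \emph{first-order rewritable} if $\Cert(q)$ is defined by a first-order sentence, with quantifiers ranging over the values in $D$ and the constants of $q$.
\end{defi}

We begin with a form of the familiar fact that a block can be discarded if it contains a useless fact (cf.\ \cite{KW17}).

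\begin{lem}\label{lem:delete}
Select one fact from each of some blocks of $D$, and let $D'$ be obtained by deleting these blocks. Suppose that in the repairs of $D$ that contain all selected facts, no match of $q$ uses a selected fact. Then $D\in\Cert(q)$ iff $D'\in\Cert(q)$.
\end{lem}
\begin{proof}
A repair of $D$ without a match restricts to a repair of $D'$ without a match. Conversely, adding the selected facts to a repair of $D'$ gives a repair of $D$ and creates no new match.
\end{proof}

Call a query \emph{binary} if all its relation symbols are binary and its constants are among $0$ and $1$. Call it \emph{pure} if it has no constants and only one relation symbol. We shall construct binary queries and then apply the next lemma.

\begin{lem}\label{lem:pure}
From a binary query $q$ one can compute a pure query $q^*$ such that $\Cert(q)\leq_m\Cert(q^*)\leq_T\Cert(q)$. The first reduction replaces each fact by one fact and adds one fixed fact. If $q$ is first-order rewritable, then so is $q^*$.
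\end{lem}
\begin{proof}
Let $R_1,\ldots,R_l$ be the symbols of $q$, let $z_0,z_1$ be new variables, and let $T$ have arity $l+4$. Write $\bar w_i$ for the $l$-tuple with $z_1$ in position $i$ and $z_0$ elsewhere. To obtain $q^*$, replace the constants $0,1$ by $z_0,z_1$, replace each atom $R_i(s,t)$ by $T(z_0,z_1,\bar w_i,s,t)$, and add the \emph{anchor} $T(z_0,z_1,z_0,\ldots,z_0)$.

Split a database over $T$ into \emph{parts} according to the first two entries $d_0,d_1$ of its facts. Every block and every match of $q^*$ lies within one part. Hence the database is in $\Cert(q^*)$ iff some part is. A part can be in $\Cert(q^*)$ only if the anchor fact $T(d_0,d_1,d_0,\ldots,d_0)$ forms a block by itself. Suppose that it does.

If $d_0=d_1$, then sending all variables to $d_0$ is a match that uses only the anchor fact, so the part is in $\Cert(q^*)$. If $d_0\neq d_1$, decode the facts that have the form of an atom $T(z_0,z_1,\bar w_i,s,t)$ as $R_i$-facts, and rename values bijectively so that $d_0,d_1$ become $0,1$. The decoded facts come from entire blocks other than the anchor block, and no match uses any further facts. So the part is in $\Cert(q^*)$ iff the decoded database is in $\Cert(q)$.

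This gives the Turing reduction. It also gives the last claim, because the decoding is first-order definable with parameters $d_0,d_1$. For the many-one reduction, encode the given database as the part $d_0=0$, $d_1=1$ and add the anchor fact.
\end{proof}

Finally we define the problems to which queries will be compared. They are standard examples of limited nondeterminism \cite{KF80}. Circuits may contain the gates $\wedge,\vee,\neg,0,1$.

\begin{defi}
A \emph{budget} is a function $m\colon\mathbb N\to\mathbb N$ such that $1^n\mapsto 1^{m(n)}$ is computable in polynomial time. $\SAT_m$ is the set of pairs $(1^n,C)$ where $C$ is a satisfiable circuit with at most $m(n)$ inputs.
\end{defi}

\section{Clause Schemes}\label{sect:schemes}

It is convenient to program in an intermediate language that has functions and several kinds of constraints. Section~\ref{subsect:intro} defines this language, and Section~\ref{subsect:red} compiles it into a single query.

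\subsection{Introduction to Clause Schemes}\label{subsect:intro}

A \emph{structure} $\calA$ consists of a finite set of values $A\supseteq\{0,1\}$ and finitely many named partial functions from $A$ to $A$, called \emph{pointers}. We also use tuple-valued pointers: the equation $f(y)=(z_1,\ldots,z_k)$ abbreviates $f_1(y)=z_1,\ldots,f_k(y)=z_k$. With each $a\in A$ we associate two propositional variables $V(a)$ and $W(a)$.

\begin{defi}
A \emph{scheme} is an expression $\pi\Rightarrow K$ with a distinguished \emph{principal variable} $x$. Here $\pi$ is a finite set of equations $f(y)=z$, where $y$ is a variable and $z$ is a variable, $0$ or $1$. The conclusion $K$ is a disjunction of literals $P(y)$ and $\neg P(y)$, where $P\in\{V,W\}$ and $y$ is a variable. We require that
\begin{enumerate}[label=(S\arabic*)]
\item no two equations have the same left-hand side;
\item every variable can be reached from $x$ by passing from $y$ to $z$ along equations $f(y)=z$;
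\item $x$ occurs in $K$, and no variable occurs twice in $K$.
\end{enumerate}
\end{defi}

By (S2), for each $a\in A$ at most one valuation $h$ with $h(x)=a$ satisfies $\pi$ in $\calA$. If it exists, we call $h(K)$ the \emph{clause of the scheme at $a$}. For a finite nonempty set $\Pi$ of schemes, $\Phi_\Pi(\calA)$ is the set of all their clauses in $\calA$. Given a set $\Psi$ of clauses and a partial truth assignment $\alpha$, we say that $(\Psi,\alpha)$ is \emph{satisfiable} if some extension of $\alpha$ satisfies $\Psi$.

\subsection{Reductions between Schemes and Queries}\label{subsect:red}

Let $\Pi$ consist of the schemes $\pi_i\Rightarrow K_i$ for $i=1,\ldots,t$, written with pairwise disjoint variables. Let $e_1,\ldots,e_t\in\{0,1\}^t$ be the unit vectors and let $\bar s$ be a $t$-tuple of new variables, the \emph{selector}. For $i\leq t$ and $b\in\{0,1\}$ we add a new pointer $g_{i,b}$ whose values are $t$-tuples.

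The query uses binary relation symbols $V$ and $W$, and two binary symbols $f$ and $f'$ for each single-valued pointer $f$. To \emph{write} the equation $f(y)=z$ into a query or a database means to add both $f(y,z)$ and $f'(y,z)$. The query $q_i$ is formed as follows.
\begin{enumerate}
\item Write all equations of $\pi_i$.
\item For each literal $P(y)$ or $\neg P(y)$ of $K_i$, let $b$ be the truth value of $P(y)$ that falsifies it. Add the atom $P(y,b)$ and write the equations
\begin{equation}\label{eq:guard}
g_{i,b}(y)=\bar s\qquad\text{and}\qquad g_{j,1-b}(y)=e_j\quad(j=1,\ldots,t).
\end{equation}
\end{enumerate}
We put $q_\Pi:=q_1\cup\ldots\cup q_t$, which is a binary query. The queries $q_i$ share only the variables $\bar s$. Let $q_i[\bar c]$ be the result of substituting the values $\bar c$ for $\bar s$. Then
\begin{equation}\label{eq:select}
q_\Pi\text{ holds}\quad\Leftrightarrow\quad\text{there is $\bar c$ such that $q_i[\bar c]$ holds for all $i$.}
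\end{equation}

The point of \eqref{eq:guard} is that a block in which both facts are useful fixes the selector. The first lemma uses this to analyse arbitrary databases.

\begin{lem}\label{lem:toclauses}
Given a database $D$, one can in polynomial time either establish that $D\in\Cert(q_\Pi)$, or compute a structure $\calA$, a set $\Psi\subseteq\Phi_\Pi(\calA)$ and a partial assignment $\alpha$ such that
\[
D\notin\Cert(q_\Pi)\quad\Leftrightarrow\quad(\Psi,\alpha)\text{ is satisfiable.}
\]
Moreover, fixed first-order formulae define in $D$ which of the two cases applies, the pointers of $\calA$, the assignment $\alpha$, and the clauses in $\Psi$.
\end{lem}
\begin{proof}
We simplify $D$ twice by Lemma~\ref{lem:delete}.

\emph{Pointers.} Consider a single-valued pointer $f$, possibly a component of some $g_{i,b}$, and a value $a$. If the $f$- and $f'$-facts with key $a$ are exactly $f(a,c)$ and $f'(a,c)$ for one value $c$, we keep them and put $f(a):=c$. Otherwise we can select a fact from each of the (at most two) blocks so that no two selected facts have the same last entry. A match that uses one of $f(a,c)$ and $f'(a,c)$ also uses the other. So Lemma~\ref{lem:delete} applies, and we delete these blocks and leave $f(a)$ undefined. This defines a structure $\calA$ on the values of $D$ together with $0$ and $1$.

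\emph{Truth values.} Consider a block of $P\in\{V,W\}$ with key $a$. If it contains a fact $P(a,c)$ with $c\notin\{0,1\}$, then no match uses this fact, and we delete the block. Suppose instead that the block is $\{P(a,0),P(a,1)\}$ and that $g_{j,b}(a)=e_j$ fails for some $j$ and $b$. Every atom $P(y,1-b)$ of $q_\Pi$ is accompanied by the equation $g_{j,b}(y)=e_j$. Hence no match uses $P(a,1-b)$, and again we delete the block.

Let $D'$ be the resulting database, and let $D_1$ be the union of its one-element blocks. Every other block of $D'$ has the form $\{P(a,0),P(a,1)\}$, with $g_{j,b}(a)=e_j$ for all $j$ and $b$. Let $\alpha$ map $P(a)$ to $b$ whenever $P(a,b)\in D_1$. The repairs of $D'$ correspond to the extensions of $\alpha$ to those variables $P(a)$ that have a block in $D'$.

If a match of $q_i[\bar c]$ uses a fact from a two-element block with key $a$, then \eqref{eq:guard} gives $\bar c=g_{i,b}(a)=e_i$ for some $b$. Therefore, when $\bar c\neq e_i$, the query $q_i[\bar c]$ holds in a repair of $D'$ iff it holds in $D_1$.

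If there is $\bar c\notin\{e_1,\ldots,e_t\}$ such that all $q_i[\bar c]$ hold in $D_1$, then $D\in\Cert(q_\Pi)$ by \eqref{eq:select}. Otherwise let $J$ be the set of all $j$ such that $q_i[e_j]$ holds in $D_1$ for every $i\neq j$. By \eqref{eq:select}, $q_\Pi$ holds in a repair of $D'$ iff $q_j[e_j]$ holds in it for some $j\in J$. Put
\[
\Psi:=\{h(K_j)\mid j\in J\text{ and $h$ is a match of $q_j[e_j]$ in $D'$}\}.
\]
Each such $h$ satisfies $\pi_j$ in $\calA$, so $\Psi\subseteq\Phi_\Pi(\calA)$. A repair contains the facts used by $h$ iff the corresponding assignment falsifies $h(K_j)$. This proves the equivalence. No step involved recursion, and each is given by a first-order formula that depends only on $\Pi$.
\end{proof}

\begin{lem}\label{lem:toquery}
Given a structure $\calA$ and a partial assignment $\alpha$, one can compute in polynomial time a database $D$ such that
\[
D\notin\Cert(q_\Pi)\quad\Leftrightarrow\quad(\Phi_\Pi(\calA),\alpha)\text{ is satisfiable.}
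\]
\end{lem}
\begin{proof}
Write into $D$ all equations $f(a)=c$ that are true in $\calA$, and the equations $g_{j,b}(a)=e_j$ for all $a\in A$ and all $j,b$. Add $P(a,b)$ whenever $\alpha$ is undefined on $P(a)$ or maps it to $b$. Finally, for all $i\neq j$ add a copy $D_{ij}$ of $q_i[e_j]$ in which the variables are replaced by fresh values.

No key in $q_i$ is a constant. Together with (S1) and (S3), this shows that every fact of $D_{ij}$ forms a block of $D$ by itself. Hence the repairs of $D$ correspond to the total assignments that extend $\alpha$. We show that $q_\Pi$ holds in a repair iff the assignment falsifies a clause of $\Phi_\Pi(\calA)$.

If the assignment falsifies a clause of the $j$th scheme, then $q_j[e_j]$ holds in the repair. For $i\neq j$ the query $q_i[e_j]$ holds in $D_{ij}$. So $q_\Pi$ holds by \eqref{eq:select}.

Conversely, let $h$ be a match of $q_\Pi$ in the repair. Let $x_i$ be the principal variable of the $i$th scheme. By (S3), $q_i$ contains an atom $P(x_i,b)$ and the equation $g_{i,b}(x_i)=\bar s$. There are two cases.
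\begin{enumerate}[label=(\alph*)]
\item $h(x_i)\in A$. Then $h(\bar s)=e_i$.
\item $h(x_i)$ is a fresh value of some $D_{kj}$. Since $P(h(x_i),b)$ is a fact, this value is the copy of a variable of $K_k$ whose literal is falsified by $b$. Among $g_{1,b},\ldots,g_{t,b}$ only $g_{k,b}$ is defined on it. Hence $k=i$, and $h(\bar s)=e_j$ with $j\neq i$.
\end{enumerate}
In either case $h(\bar s)=e_j$ for some $j$. For $i=j$ case (b) is then impossible, so $h(x_j)\in A$. By (S2), $h$ maps all variables of the $j$th scheme into $A$ and satisfies $\pi_j$ in $\calA$. Thus $h(K_j)$ is a clause of $\Phi_\Pi(\calA)$, and the assignment falsifies it.
\end{proof}

\section{Schemes for Turing Machines}\label{sect:tm}

Let $M$ be a deterministic Turing machine with a two-way infinite tape, states $Q$, an alphabet $\Gamma$ that contains a blank, and a partial transition function $\delta\colon Q\times\Gamma\to Q\times\Gamma\times\{L,R\}$. Some states may be designated as \emph{ticking}, and a configuration ticks if its state does. A configuration is a tuple $(p,a,w_L,w_R)$, where $a$ is the scanned symbol and $w_L,w_R\in\Gamma^\omega$ list the cells on either side, nearest first. We identify the elements of $\Gamma$ and of $Q\times\Gamma$ with bit tuples of fixed lengths.

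An element of a structure describes a configuration by a tuple-valued pointer $\ptr{lab}$, for the state and the scanned symbol, and by pointers $\ptr{side}_L$ and $\ptr{side}_R$ to two lists. Lists are given by a tuple-valued pointer $\ptr{hd}$ and a pointer $\ptr{tl}$. A further pointer $\ptr{cnt}$ is used to count ticks.

\begin{defi}
Let $\delta(p,a)=(p',b,d)$, let $\bar d$ be the direction opposite to $d$, and let $a'\in\Gamma$. The corresponding \emph{step scheme} has principal variable $x$, conclusion $\neg W(x)\vee W(x')$, and equations
\begin{gather*}
\ptr{next}(x)=x',\quad \ptr{lab}(x)=(p,a),\quad \ptr{lab}(x')=(p',a'),\\
\ptr{side}_d(x)=y,\quad \ptr{side}_d(x')=y',\quad \ptr{hd}(y)=a',\quad \ptr{tl}(y)=y',\\
\ptr{side}_{\bar d}(x)=z,\quad \ptr{side}_{\bar d}(x')=z',\quad \ptr{hd}(z')=b,\quad \ptr{tl}(z')=z,
\end{gather*}
together with the \emph{counter equations}
\[
\begin{cases}
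\ptr{cnt}(x)=v,\quad \ptr{cnt}(x')=v&\text{if $p$ is not ticking,}\\
\ptr{cnt}(x)=v,\quad \ptr{cnt}(x')=v',\quad \ptr{succ}(v')=v&\text{if $p$ is ticking.}
\end{cases}
\]
A \emph{chain} of length $k$ in a structure is a sequence $u_0,\ldots,u_k$ such that $\neg W(u_j)\vee W(u_{j+1})$ is a clause of a step scheme for each $j<k$.
\end{defi}

For an element $c$ of a structure, let $\word(c)\in\Gamma^\omega$ have the letters $\ptr{hd}(c)$, $\ptr{hd}(\ptr{tl}(c))$, and so on. If we reach an element at which $\ptr{tl}$ is undefined or $\ptr{hd}$ is not a symbol, then that letter and all later ones are blank. If $\ptr{lab}(u)=(p,a)$ and both side pointers are defined at $u$, we put
\[
\conf(u):=\bigl(p,a,\word(\ptr{side}_L(u)),\word(\ptr{side}_R(u))\bigr).
\]

\begin{lem}\label{lem:sound}
If $u_0,\ldots,u_k$ is a chain and $k\geq 1$, then $\conf(u_0),\ldots,\conf(u_k)$ are consecutive configurations of $M$. Furthermore, $\ptr{cnt}(u_0)=\ptr{succ}^i(\ptr{cnt}(u_k))$, where $i$ is the number of $j<k$ such that $\conf(u_j)$ ticks.
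\end{lem}
\begin{proof}
The equations of a step scheme give $\word(y)=a'\,\word(y')$ and $\word(z')=b\,\word(z)$. This says exactly that $\conf(x')$ is the successor of $\conf(x)$. The second claim follows from the counter equations by induction on $k$.
\end{proof}

\begin{lem}\label{lem:complete}
Let $C_0,\ldots,C_T$ be consecutive configurations of $M$. There is a structure of size $O(T+1)$, in which only $\ptr{hd}$ and $\ptr{tl}$ are defined, with elements $\ell_0,\ldots,\ell_T$ and $r_0,\ldots,r_T$ such that $r_0=0$ and the following holds. Say that a new element $u$ \emph{represents time $t$} if $\ptr{lab}(u)$ gives the state and scanned symbol of $C_t$, $\ptr{side}_L(u)=\ell_t$ and $\ptr{side}_R(u)=r_t$. If $u$ and $\ptr{next}(u)$ represent times $t$ and $t+1$, then the equations of a step scheme hold at $u$, except possibly the counter equations. The structure is computable in polynomial time from $C_0$ restricted to the cells within distance $T$ of the head.
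\end{lem}
\begin{proof}
Start with two lists of $T+1$ elements whose first $T$ elements hold the nearest $T$ symbols on either side in $C_0$. Let $\ell_0$ and $r_0=0$ be their first elements. If step $t$ writes $b$ and moves right, put $r_{t+1}:=\ptr{tl}(r_t)$ and let $\ell_{t+1}$ be a fresh element with $\ptr{hd}(\ell_{t+1})=b$ and $\ptr{tl}(\ell_{t+1})=\ell_t$. A move to the left is symmetric.
\end{proof}

\section{Upper Bound for the Query of a Budget}\label{sect:upper}

Fix a budget $m$. A \emph{clock} for $m$ is a machine $M$ with a non-ticking start state $p_0$ and non-blank symbols $\triangleright$, $\mathtt I$, $\#$ that behaves as follows from every configuration $(p_0,\triangleright,w_L,w_R)$.
\begin{itemize}
\item If $w_R$ begins with $\mathtt I^n\#$, then $M$ halts in time polynomial in $n$, and exactly $m(n)$ configurations of the run tick.
\item If $w_R$ has no such prefix, then no configuration of the run ticks.
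\end{itemize}
A clock is obtained effectively from a polynomial-time machine for $m$. It first scans to the right to check the prefix. It then computes $1^{m(n)}$, keeping end markers around its work space and overwriting each new cell before using it. Finally it erases the output, ticking once for each symbol.

Fix a clock $M$. The set $\Pi_m$ consists of the step schemes of $M$ and the following schemes, all with principal variable $x$.

\smallskip\noindent
\textbf{1) Start.}
\[
\ptr{first}(x)=u,\ \ \ptr{cnt}(u)=x,\ \ \ptr{lab}(u)=(p_0,\triangleright),\ \ \ptr{side}_R(u)=0\ \ \Rightarrow\ \ V(x)\vee W(u).
\]
\textbf{2) End.} For each ticking state $p$ and each $a\in\Gamma$:
\[
\ptr{lab}(x)=(p,a),\ \ \ptr{cnt}(x)=0,\ \ \ptr{out}(x)=y\ \ \Rightarrow\ \ \neg W(x)\vee V(y).
\]
\textbf{3) Gate.} For $j=1,2$:
\[
\ptr{fst}_j(x)=y,\ \ \ptr{snd}_j(x)=z\ \ \Rightarrow\ \ \neg V(y)\vee\neg V(z)\vee V(x).
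\]
Conditions (S1)--(S3) hold by inspection. We let $q_m:=q_{\Pi_m}$.

Only start clauses are not Horn, and a structure may contain any number of them. However, the choice offered by a start clause has an effect on the $V$-variables only if its $W$-literal leads along a chain to an end clause. We show that at most $m(n)$ start clauses can have this property, whatever the structure is.

\begin{thm}\label{thm:upper}
The complement of $\Cert(q_m)$ is many-one reducible to $\SAT_m$.
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:toclauses}. If it establishes that $D\in\Cert(q_m)$, we output a fixed negative instance. Otherwise we obtain $\calA$, $\alpha$ and $\Psi\subseteq\Phi_{\Pi_m}(\calA)$.

Suppose that $\word(0)$ begins with $\mathtt I^n\#$. The elements $\ptr{tl}^j(0)$ for $j\leq n$ then have pairwise different words, so $n<|A|$. We put
\[
Z:=\{\ptr{succ}^i(0)\mid i<m(n)\},
\]
omitting undefined terms. If $\word(0)$ has no such prefix, we put $n:=0$ and $Z:=\emptyset$. In both cases $n$ and $Z$ are computable in polynomial time, and $|Z|\leq m(n)$.

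Suppose that $\Psi$ contains the start clause at $a$. Let $U_a$ be the set of elements reachable from $\ptr{first}(a)$ along chains, possibly of length $0$, whose clauses belong to $\Psi$.

\smallskip\noindent
\emph{Claim.} If $a\notin Z$, then there is no end clause at any element of $U_a$.

\smallskip
Suppose that $u_0,\ldots,u_k$ is a chain with $u_0=\ptr{first}(a)$ and that there is an end clause at $u_k$. Since $p_0$ is not ticking, $k\geq1$. The start scheme gives $\conf(u_0)=(p_0,\triangleright,w_L,\word(0))$ for some $w_L$. By Lemma~\ref{lem:sound} the run from this configuration reaches $\conf(u_k)$, which ticks. Hence $\word(0)$ begins with $\mathtt I^n\#$, and the number $i$ of ticks before time $k$ is less than $m(n)$. By the same lemma,
\[
a=\ptr{cnt}(u_0)=\ptr{succ}^i(\ptr{cnt}(u_k))=\ptr{succ}^i(0)\in Z.
\]
This proves the claim.

\smallskip
We now remove from $\Psi$ all start clauses at elements $a\notin Z$. If $\alpha$ maps $W(u)$ to $0$ for some $u\in U_a$, we replace the start clause at $a$ by the unit clause $V(a)$. Otherwise we simply drop it. Let $\Psi'$ be the result.

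Every extension of $\alpha$ that satisfies $\Psi$ satisfies the new unit clauses, because the chain to $u$ forces $W(\ptr{first}(a))$ to be false. Conversely, take an extension of $\alpha$ that satisfies $\Psi'$. For every dropped start clause, at $a$ say, reset $W(u)$ to $1$ for all $u\in U_a$. This agrees with $\alpha$ and satisfies the dropped clauses. The replaced clauses hold because their unit clauses do. The variables $W(u)$ occur negatively only in step and end clauses. Step clauses of $\Psi$ remain true because each $U_a$ is closed under them, and end clauses are unaffected by the claim. Hence $(\Psi,\alpha)$ is satisfiable iff $(\Psi',\alpha)$ is.

All clauses of $\Psi'$ are Horn, except for at most $|Z|$ start clauses with two literals each. Selecting one literal from each of them leaves a Horn formula, whose satisfiability together with $\alpha$ is decidable in polynomial time. So we can construct in polynomial time a circuit $C$ with at most $|Z|\leq m(n)$ inputs that accepts exactly the successful selections. We output $(1^n,C)$.
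\end{proof}

\section{Lower Bound for the Query of a Budget}\label{sect:lower}

For the converse we build a structure in which each input of a circuit has an intact chain of its own.

\begin{thm}\label{thm:lower}
$\SAT_m$ is many-one reducible to the complement of $\Cert(q_m)$.
\end{thm}
\begin{proof}
Let $(1^n,C)$ be given. We may assume that $C$ has $k\leq m(n)$ inputs, since otherwise we can replace the instance by a negative one without inputs. By Lemma~\ref{lem:toquery} it suffices to construct $\calA$ and $\alpha$ such that $(\Phi_{\Pi_m}(\calA),\alpha)$ is satisfiable iff $C$ is. Pointers are undefined wherever we do not specify them.

By De Morgan's laws we obtain a monotone circuit $C'$ with binary gates and constants, over inputs $y_0,\bar y_0,\ldots,y_{k-1},\bar y_{k-1}$, that computes $\neg C$ whenever each $\bar y_i$ is the negation of $y_i$. We may assume that its output is an $\wedge$-gate. The nodes of $C'$ are elements of $\calA$, with $y_0=0$ and $\ptr{succ}(y_i)=y_{i+1}$ for $i<k-1$. At an $\wedge$-gate with arguments $a,b$ we let $\ptr{fst}_1$ point to $a$ and $\ptr{snd}_1$ to $b$. At an $\vee$-gate we let $\ptr{fst}_1,\ptr{snd}_1$ point to $a$ and $\ptr{fst}_2,\ptr{snd}_2$ to $b$. The assignment $\alpha$ makes $V$ true at the constant gates $1$ and false at the output.

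Run $M$ from $\triangleright\mathtt I^n\#$ on an otherwise blank tape, and add to $\calA$ the structure that Lemma~\ref{lem:complete} gives for this run. Let $t_0<t_1<\ldots$ be its $m(n)$ ticking times. For each $i<k$ add elements $u_{i,0},\ldots,u_{i,t_i}$ such that $u_{i,t}$ represents time $t$, and put
\begin{gather*}
\ptr{first}(y_i):=u_{i,0},\qquad \ptr{next}(u_{i,t}):=u_{i,t+1}\ \ (t<t_i),\qquad \ptr{out}(u_{i,t_i}):=\bar y_i,\\
\ptr{cnt}(u_{i,t}):=y_{i-j},\quad\text{where $j$ is the number of ticking times smaller than $t$.}
\end{gather*}
The construction takes polynomial time. The counter equations hold at each step, $\ptr{cnt}(u_{i,0})=y_i$, and $\ptr{cnt}(u_{i,t_i})=y_0=0$. Therefore $\Phi_{\Pi_m}(\calA)$ contains, for each $i<k$, the clauses
\begin{equation}\label{eq:wire}
V(y_i)\vee W(u_{i,0}),\qquad \neg W(u_{i,t})\vee W(u_{i,t+1})\ \ (t<t_i),\qquad \neg W(u_{i,t_i})\vee V(\bar y_i).
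\end{equation}
Its only other clauses are the gate clauses, because $\ptr{first}$, $\ptr{next}$ and $\ptr{out}$ are defined nowhere else.

The $W$-variables can be chosen to satisfy \eqref{eq:wire} iff $V(y_i)\vee V(\bar y_i)$ holds. Given the values of $V$ at the inputs, the gate clauses and $\alpha$ can be satisfied iff $C'$ outputs $0$. So $(\Phi_{\Pi_m}(\calA),\alpha)$ is satisfiable iff $C'$ outputs $0$ on some input in which at least one of $y_i,\bar y_i$ is true for each $i$. By monotonicity we may take exactly one of them to be true, and then the condition says that $C$ is satisfiable.
\end{proof}

\section{Intermediate Problems in Consistent Query Answering}\label{sect:main}

Theorems~\ref{thm:upper} and~\ref{thm:lower} and Lemma~\ref{lem:pure} combine to give the main result.

\begin{thm}\label{thm:main}
From a polynomial-time machine for a budget $m$ one can compute a binary query $q_m$ and a pure query $q_m^*$ with the following properties.
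\begin{enumerate}
\item $\Cert(q_m)$ and the complement of $\SAT_m$ are many-one equivalent.
\item $\Cert(q_m)\leq_m\Cert(q_m^*)\leq_T\Cert(q_m)$.
\end{enumerate}
\end{thm}

It remains to choose budgets. The next lemma is Ladner's delayed diagonalization \cite{L75}, applied to the budget instead of the length of the instance.

\begin{lem}\label{lem:ladner}
Assume that $\PT\neq\NP$, and let $B_1,\ldots,B_k$ be decidable sets outside $\PT$, where $k\geq 1$. There is a budget $m$ such that $\SAT_m\notin\PT$ and $B_i\not\leq_T\SAT_m$ for all $i$.
\end{lem}
\begin{proof}
List effectively a sequence of requirements. Those with even numbers state, for each machine $N$ with a polynomial time bound attached, that $N$ does not decide $\SAT_m$. Those with odd numbers state, for each such oracle machine $N$ and each $i$, that $N$ with oracle $\SAT_m$ does not decide $B_i$. A requirement holds iff some input witnesses it. We fix a procedure that searches exhaustively for a witness and that asks for a value $m(j)$ only after writing $j$ in unary.

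We define a function $r$ along with $m$. Put $r(0):=0$. Let $m(n):=n$ if $r(n)$ is even, and $m(n):=0$ otherwise. To compute $r(n+1)$, run the search for requirement $r(n)$ for $n$ steps. This needs only the values $m(0),\ldots,m(n)$. Put $r(n+1):=r(n)+1$ if a witness is found, and $r(n+1):=r(n)$ otherwise. Computing these values in order takes polynomial time, so $m$ is a budget.

Suppose that $r$ is eventually constant with value $j$. Then requirement $j$ has no witness. If $j$ is even, then $\SAT_m\in\PT$ and $m(n)=n$ for almost all $n$, so circuit satisfiability is in $\PT$. If $j$ is odd, then some $B_i$ reduces to $\SAT_m$, and $\SAT_m\in\PT$ because $m$ is bounded. Both cases contradict the assumptions. Hence $r$ is unbounded and all requirements hold.
\end{proof}

\begin{thm}\label{thm:nodich}
Assume that $\PT\neq\NP$. Then there is a pure query $q$ such that $\Cert(q)$ is neither in $\PT$ nor $\coNP$-hard, even under Turing reductions. Furthermore, the problems $\Cert(q)$ for pure $q$ belong to infinitely many polynomial-time Turing degrees. The same holds for binary queries.
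\end{thm}
\begin{proof}
For the first claim, apply Lemma~\ref{lem:ladner} with $B_1$ the satisfiability problem, and then Theorem~\ref{thm:main}. If there were only finitely many degrees, we could apply the lemma to representatives $B_1,\ldots,B_k$ of those outside $\PT$. Theorem~\ref{thm:main} would then give a query whose degree is not on the list.
\end{proof}

If $\PT=\NP$, then every $\Cert(q)$ is in $\PT$. Thus the dichotomy conjecture is equivalent to $\PT=\NP$. Under a stronger hypothesis no diagonalization is needed. The exponential time hypothesis \cite{IP01} implies that 3-SAT with $k$ variables cannot be solved in time $2^{o(k)}$.

\begin{cor}\label{cor:eth}
Let $m(n):=\lceil\log_2(n+1)\rceil^2$. Then $\Cert(q_m^*)$ is decidable in time $N^{O(\log N)}$ on databases of size $N$. Under the exponential time hypothesis it is neither in $\PT$ nor $\coNP$-hard.
\end{cor}
\begin{proof}
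Exhaustive search decides $\SAT_m$ in time $N^{O(\log N)}$, and this bound is preserved by the reductions of Theorem~\ref{thm:main}. So $\coNP$-hardness would give a quasi-polynomial algorithm for 3-SAT. On the other hand, a formula with $k$ variables becomes an instance of $\SAT_m$ when paired with $n=2^{\lceil\sqrt k\rceil}$. So membership in $\PT$ would solve 3-SAT in time $2^{O(\sqrt k)}$.
\end{proof}

\begin{cor}\label{cor:meta}
Assume that $\PT\neq\NP$. Given a pure query $q$, it is undecidable whether $\Cert(q)$ is in $\PT$, and undecidable whether it is $\coNP$-complete.
\end{cor}
\begin{proof}
Given a Turing machine $N$, let $m(n):=n$ if $N$ halts on the empty input within $n$ steps, and $m(n):=0$ otherwise. By Theorem~\ref{thm:main} we can compute $q_m^*$ from $N$. The problem $\Cert(q_m^*)$ is $\coNP$-complete if $N$ halts and is in $\PT$ if it does not.
\end{proof}

\section{Undecidability of First-Order Rewritability}\label{sect:fo}

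We now use the step schemes alone. A database may start a chain in any configuration, so the relevant property of a machine is its behaviour on all configurations. A machine is \emph{mortal} if it halts from every configuration, with arbitrary state and arbitrary infinite tape contents. Hillebrand et al.\ \cite{HKMV95} used this property in a similar way to study boundedness of Datalog programs.

\begin{thm}[\cite{Ho66}]\label{thm:hooper}
It is undecidable whether a deterministic Turing machine is mortal.
\end{thm}

Whether a machine makes $k$ steps from a configuration depends only on the state and on the cells within distance $k$ of the head. By K\"onig's lemma, a mortal machine therefore has a common bound on the lengths of all its runs. We also use the theorem that parity is not computable by circuits of constant depth, unbounded fan-in and polynomial size \cite{A83,FSS84}.

\begin{thm}\label{thm:fo}
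It is undecidable whether a given pure query is first-order rewritable. The same holds for binary queries.
\end{thm}
\begin{proof}
Let $M$ be a machine with at least one transition and no ticking states. Let $\Pi$ be the set of its step schemes, and put $q:=q_\Pi$. We show that $q$ and $q^*$ are both rewritable if $M$ is mortal, and that neither is rewritable otherwise. The result then follows from Theorem~\ref{thm:hooper}.

Assume first that $M$ is mortal and that its runs have at most $B$ steps. By Lemma~\ref{lem:sound} every chain in every structure has length at most $B$. Consider the pair $(\Psi,\alpha)$ of Lemma~\ref{lem:toclauses}. All clauses of $\Psi$ are implications between two $W$-variables. Hence the pair is unsatisfiable iff some chain with clauses in $\Psi$ leads from a variable that $\alpha$ makes true to one that $\alpha$ makes false. Since the length of the chain is bounded and $\Psi$ and $\alpha$ are first-order definable, this is a first-order property of the database. So $q$ is rewritable, and by Lemma~\ref{lem:pure} so is $q^*$.

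Assume then that $M$ is not mortal. For each $T\geq1$ take a run with $T$ steps and the structure of Lemma~\ref{lem:complete}. For $t\leq T$ and $j\in\{0,1\}$ add an element $u_{t,j}$ that represents time $t$, with $\ptr{cnt}(u_{t,j})=0$. Given bits $\beta_1,\ldots,\beta_T$, put
\[
\ptr{next}(u_{t-1,j}):=u_{t,\,j\oplus\beta_t}\qquad(1\leq t\leq T).
\]
Let $\alpha$ make $W(u_{0,0})$ true and $W(u_{T,1})$ false. The clauses form two disjoint chains, and they are unsatisfiable together with $\alpha$ iff $\beta_1\oplus\ldots\oplus\beta_T=1$. So this is also the condition under which the database of Lemma~\ref{lem:toquery} belongs to $\Cert(q)$.

For fixed $T$, these databases all have the same $O(T)$ values, and the presence of each fact depends on at most one bit $\beta_t$. The same is true after the first reduction of Lemma~\ref{lem:pure}. Expanding the quantifiers of a rewriting of $q$ or $q^*$ would thus give circuits of constant depth and polynomial size for parity, which is impossible.
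\end{proof}

\section{Conclusion}\label{sect:conclusion}

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
queries & complexity of $\Cert(q)$ & rewritability\\
\midrule
no repeated symbol & $\PT$ or $\coNP$-complete \cite{KW17} & decidable \cite{KW17}\\
paths & $\PT$ or $\coNP$-complete \cite{KOW21} & decidable \cite{KOW21}\\
binary & infinitely many degrees [Thm.~\ref{thm:nodich}] & undecidable [Thm.~\ref{thm:fo}]\\
pure & infinitely many degrees [Thm.~\ref{thm:nodich}] & undecidable [Thm.~\ref{thm:fo}]\\
\bottomrule
\end{tabular}
\medskip
\caption{Conjunctive queries under primary keys. The entries that refer to Theorem~\ref{thm:nodich} assume $\PT\neq\NP$.}\label{tab}
\end{table}

We have shown that entailment from a single dependence atom, with a fixed conjunctive query as its conclusion and the team as its input, has no finite complexity classification unless $\PT=\NP$. The undecidability of first-order rewritability needs no such assumption. Both results carry over to subset repairs under every class of constraints that contains primary keys, such as functional dependencies and denial constraints.

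Our queries are large and repeat their relation symbols many times. We do not know the least number of atoms for which the dichotomy fails; it holds for two \cite{PSS24}. Nor do we know whether it holds when each symbol occurs at most twice. Finally, Lemma~\ref{lem:delete} preserves the existence of a falsifying repair but not the number of such repairs, so our argument leaves the classification of the associated counting problems open.

\end{document}
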